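# The Price of Stability of Undirected Network Design Games Is O(log log n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Can the structure of the strategy sets make the best equilibrium of a congestion game much cheaper than in the worst case? We study this question under fair cost sharing. With $n$ players, the price of stability is the harmonic number $H_n$ for general strategy sets, for singleton strategies and for directed networks. For undirected networks, no asymptotically better bound has been known, to our knowledge, since the model was introduced in 2004. We prove a bound of $O(\log\log n)$ for every undirected network and arbitrary pairs of terminals. The bound holds for every minimizer of Rosenthal's potential, and for these equilibria it is optimal up to a factor $O(\log\log\log n)$. It also extends to approximate equilibria of weighted games. Whether the price of stability is constant remains open.

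## 1 Introduction

In a congestion game [19], each player selects a set of resources and pays for each of them an amount that depends on its number of users. The *price of anarchy* compares the worst pure Nash equilibrium with a social optimum, and the *price of stability* does the same for the best one.

Bilò and Vinci [7] ask how far the inefficiency of such games depends on the combinatorics of the strategy sets. For non-decreasing latency functions their answer is mostly negative. Under mild assumptions, the worst price of anarchy is already attained by *load balancing games*, in which every strategy is a single resource.

We consider the same question for *fair cost sharing*, where a resource of cost $c$ charges $c/x$ to each of its $x$ users. Here the price of anarchy is $n$ even with two resources, so the informative measure is the price of stability. Anshelevich et al. [2] proved that it is at most $H_n=1+1/2+\dots+1/n$. Load balancing games again attain the worst case. Let player $i$ choose between a private resource of cost $1/i$ and a common one of cost $1+\delta$. The only equilibrium then uses all the private resources.

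This example can be drawn as a directed network. It breaks down in an undirected one, where players can reach each other's private edges. Anshelevich et al. asked for the price of stability of undirected networks. Asymptotic progress has been confined to *multicast games*, in which all players have the same sink, and *broadcast games*, in which moreover every vertex hosts a player (Table 1).

| Strategy sets | Lower bound | Earlier upper bound | This work |
|---|---|---|---|
| Singletons, or directed paths | $H_n$ [2] | $H_n$ [2] | |
| Undirected, arbitrary terminals | 2.245 [5] | about $H_{n/2}$ [17] | $O(\log\log n)$ |
| Undirected, multicast | 1.862 [5] | $O(\log n/\log\log n)$ [16] | $6\log_2\ln n+18$ |
| Undirected, broadcast | 1.818 [5] | $O(1)$ [6] | |

*Table 1. The price of stability under fair cost sharing.*

### 1.1 Our Contribution

*For unweighted players*, every potential minimizer of an undirected network design game costs $O(\log\log n)$ times the optimum (Theorem 1). Potential minimizers are exact equilibria, so this bounds the price of stability (Corollary 1).

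*For weighted players*, with weights in $[1,w_{\max}]$ summing to $W$, some $O(1+\log w_{\max})$-approximate equilibrium costs $O(\log\log W)$ times the optimum (Corollary 2).

*For multicast games*, a shorter argument gives explicit constants (Theorem 2). We also construct multicast games in which every potential minimizer costs $\Omega(\log\log n/\log\log\log n)$ times the optimum (Theorem 3).

The classical proof compares a potential minimizer with the optimum. We compare it with one profile for each load threshold $\Lambda$. That profile closes almost all edges of load at most $\Lambda$. It diverts their traffic to the optimal forest, the heavily loaded edges and a cheap set of shortcuts. The detours are longer than the closed edges by a polylogarithmic factor, and only the logarithm of this factor enters the potential.

### 1.2 Significance

Undirected networks turn out to be exponentially better than the worst case for fair cost sharing. Neither singleton strategies nor directed networks give any improvement. We need no common sink and no assumption on the graph.

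The result also concerns a natural equilibrium. Potential minimizers are the profiles selected by logit dynamics as the noise vanishes, and their inefficiency has been studied in its own right [3, 14]. Theorems 1 and 3 determine it up to a triply logarithmic factor. In particular, a proof of a constant price of stability must use other equilibria.

### 1.3 Related Work

For arbitrary terminals, Disser et al. [10] improved $H_n$ to $(1-\Theta(n^{-4}))H_n$. Mamageishvili et al. [17] obtained $H_{n/2}+\epsilon$ for large $n$. The lower bounds in the last three rows of Table 1 are due to Bilò et al. [5].

For multicast games, Li [16] proved $O(\log n/\log\log n)$, and Freeman et al. [12] proved a constant bound on quasi-bipartite graphs. For broadcast games, the bounds $O(\log\log n)$ [11] and $O(\log\log\log n)$ [15] preceded the constant bound of Bilò, Flammini and Moscardelli [6]. Kawase and Makino [14] placed the worst ratio for potential minimizers of broadcast games between $\Omega(\sqrt{\log\log n})$ and $O(\sqrt{\log n})$.

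For weighted players, Chen and Roughgarden [9] obtained approximate equilibria from a logarithmic potential, and Corollary 2 follows their approach. Albers [1] showed that exact equilibria of undirected weighted games can have price of stability $\Omega(\log W/\log\log W)$.

Three ideas in our proofs come from approximation algorithms. Mansour and Peleg [18] applied light spanners to network design. Our clustering step is a simple relative of the prize-collecting clustering of Bateni et al. [4]. The random leaders in Theorem 2 adapt the demand aggregation used for buy-at-bulk problems by Gupta et al. [13].

## 2 Definitions and Notation

**Network Design Games.** A game consists of an undirected multigraph $G=(V,E)$ with edge costs $c_e>0$, and $n\ge3$ players. Edges of cost zero can be contracted, so positivity is no restriction. Player $i$ has a weight $w_i\ge1$ and two distinct *terminals* $s_i,t_i$ in the same component. Her strategies are the simple $s_i$–$t_i$ paths. Let $W=\sum_i w_i$. The game is *unweighted* if all weights are 1, in which case $W=n$. For $F\subseteq E$, write $c(F)=\sum_{e\in F}c_e$.

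**Strategy Profiles and Cost Functions.** In a profile $\sigma=(P_1,\dots,P_n)$, the *load* of an edge is $k_e=\sum_{i:e\in P_i}w_i$. Player $i$ pays $\sum_{e\in P_i}c_ew_i/k_e$. The social cost is
$$\mathsf{SUM}(\sigma)=\sum_{e:k_e>0}c_e,$$
and its minimum is $\mathsf{OPT}$. The edges used by an optimal profile form a forest $T$ whose leaves are terminals.

**Solution Concepts and Quality Metrics.** A profile is an *$\alpha$-approximate equilibrium* if no player pays more than $\alpha$ times what she would pay after a unilateral deviation. For $\alpha=1$ it is a *pure Nash equilibrium*. The price of stability is the least value of $\mathsf{SUM}(\sigma)/\mathsf{OPT}$ over pure Nash equilibria.

**The Potential.** Extend the harmonic numbers to real $x\ge0$ by
$$H(x)=\sum_{j\ge1}\Big(\frac1j-\frac1{j+x}\Big).$$
This function is increasing, strictly concave and subadditive, with $H(0)=0$ and $H(1)=1$. Comparing $H'(x)=\sum_{j\ge1}(j+x)^{-2}$ with an integral gives, for $x>0$,
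$$\frac1{1+x}\le H'(x)\le\min\Big\{\frac1x,\frac2{1+x}\Big\}.\tag{1}$$
Consequently, for $x\ge1$ and $y\ge0$,
$$\ln x<H(x)\le1+\ln x,\qquad H(x+y)-H(x)\le\ln(1+y/x).\tag{2}$$

Define $\Phi(\sigma)=\sum_ec_eH(k_e)$. A *potential minimizer* is a profile that minimizes $\Phi$. In an unweighted game, a unilateral deviation changes $\Phi$ by exactly the change in the deviator's cost [19]. Potential minimizers are then pure Nash equilibria.

In every game, a potential minimizer satisfies
$$\mathsf{SUM}(\sigma)\le\Phi(\sigma)\le H(W)\cdot\mathsf{OPT}.\tag{3}$$
For a fixed potential minimizer, put
$$\Psi(x)=\sum_{e:\,k_e\le x}c_eH(k_e),\qquad C(x,y)=\sum_{e:\,x<k_e\le y}c_e.$$

We sometimes assign walks to players. A walk can be shortened to a simple path without increasing any load.

## 3 Games with Arbitrary Terminals

### 3.1 Preliminary Definitions and Technical Lemmas

The first two lemmas remove any dependence on the size of the graph. Their proofs are in the appendix.

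**Lemma 1.** *In a potential minimizer, if two players' paths both contain vertices $u$ and $v$, then they coincide between $u$ and $v$.*

**Lemma 2.** *To bound $\mathsf{SUM}(\sigma)/\mathsf{OPT}$ for potential minimizers, it suffices to bound $\mathsf{SUM}(\sigma)$ for a potential minimizer $\sigma$ in the following setting:*

1. *The graph has at most $N:=3n^2$ vertices.*
2. *There is an edge set $T$ with $c(T)=1$ that connects every pair $s_i,t_i$.*
3. *No edge of $T$ is used in $\sigma$.*

A *$t$-spanner* of a finite metric space is a graph on its points, with edges weighted by their distances, whose shortest paths exceed the original distances by a factor at most $t$. We use one external result.

**Lemma 3** (Chandra, Das, Narasimhan and Soares [8]). *There is an absolute constant $\gamma\ge1$ such that, for $N\ge3$, every metric space with at most $N$ points has a $(\gamma\ln^2N)$-spanner whose weight is at most $\gamma$ times that of a minimum spanning tree.*

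Set
$$t=\gamma\ln^2N,\qquad K=2H(N),\qquad a=\gamma(1+K\log_2N).$$

The next lemma constructs the detours. The length of a player's detour is bounded in terms of the part of her path *outside* a given edge set $B$, however long the part inside $B$ may be.

**Lemma 4.** *Consider an undirected graph with at most $N$ vertices and positive edge lengths $\ell$. Let $B$ be a set of edges. Let $P_1,\dots,P_n$ be simple paths, each having its two ends connected in $B$. Then there are edge sets $A$ and $D_1,\dots,D_n\subseteq A\cup B$ such that:*

1. *$\ell(A)\le a\,\ell(B)$;*
2. *$(P_i\cap B)\cup D_i$ connects the ends of $P_i$, for every $i$;*
3. *$\ell(D_i)\le2t\,\ell(P_i\setminus B)$, for every $i$.*

*Proof.* Let $d$ be the shortest-path distance with respect to $\ell$.

**Step 1: clusters.** Partition the vertices into *clusters*, initially the components of $(V,B)$, including isolated vertices. The *mass* $m(U)$ of a cluster $U$ is the total length of the edges of $B$ inside it. While two distinct clusters satisfy $d(U,U')\le K\min\{m(U),m(U')\}$, replace them by their union. At the end, distinct clusters satisfy
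$$d(U,U')>K\min\{m(U),m(U')\}.\tag{4}$$

Charge the distance $d(U,U')$ of each merger to the side with fewer vertices, breaking ties arbitrarily. The charge is at most $K$ times the mass of that side. An edge of $B$ lies on the charged side at most $\log_2N$ times, because its cluster at least doubles in size each time. The merger distances therefore sum to at most $K\log_2N\cdot\ell(B)$.

In the metric $d$, each final cluster is spanned by its edges of $B$ together with one closest pair per merger. Hence the minimum spanning trees of the final clusters have total weight at most $(1+K\log_2N)\,\ell(B)$.

Apply Lemma 3 to each final cluster, and replace every spanner edge by a shortest path of the graph. Let $A$ be the union of these paths. Then claim 1 holds, and any two vertices $u,v$ of one cluster are joined in $A$ by a path of length at most $t\,d(u,v)$.

**Step 2: paths through small clusters.** Let $Q$ be a simple path. List the clusters that meet it as $U_1,\dots,U_p$, in any order of non-increasing mass. We claim that
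$$\text{if no edge of }Q\cap B\text{ lies inside }U_1,\text{ then }\ell(Q)\le2\,\ell(Q\setminus B).\tag{5}$$

For $j\ge2$, choose a vertex of $Q$ in each of $U_1,\dots,U_j$. By (4), these $j$ vertices are pairwise at distance more than $Km(U_j)$. Thus $\ell(Q)\ge(j-1)Km(U_j)$.

Every edge of $B$ lies inside a cluster. Under the hypothesis of (5), it follows that
$$\ell(Q\cap B)\le\sum_{j=2}^pm(U_j)\le\frac{\ell(Q)}K\sum_{j=2}^p\frac1{j-1}\le\frac{\ell(Q)}2.$$
This proves (5).

**Step 3: detours.** Both ends of $P_i$ lie in one cluster $U$. There are two cases.

*Case 1: $P_i$ meets a cluster of mass greater than $m(U)$.* Let $Q$ be the prefix of $P_i$ that ends at the first vertex of such a cluster. That cluster has the largest mass among those meeting $Q$, and it contains no edge of $Q$. By (4) and (5),
$$m(U)\le\ell(Q)\le2\,\ell(P_i\setminus B).$$
Let $D_i$ be a simple path in $B$ between the ends of $P_i$. Its length is at most $m(U)$, so claims 2 and 3 hold.

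*Case 2: no cluster meeting $P_i$ has mass greater than $m(U)$.* Cut $P_i$ at all its vertices in $U$. Keep the pieces that consist of a single edge of $B$. Every other piece $Q$ has both ends in $U$ and contains no edge of $B$ inside $U$. So (5) applies with $U_1=U$. By Step 1, the ends of $Q$ are joined in $A$ by a path of length at most
$$t\,\ell(Q)\le2t\,\ell(Q\setminus B).$$
Let $D_i$ be the union of these paths. Claim 2 holds by construction, and claim 3 follows by summing over the pieces. ∎

We now apply Lemma 4 to a potential minimizer. Put
$$\rho=a\,(1+H(W)),\qquad R=2t\rho H(W),\qquad L=\ln R.$$
Since $3\le n\le W$, we have $R=O(\log^6W)$ and $3\le L=O(\log\log W)$.

**Lemma 5.** *In the setting of Lemma 2, for every $\Lambda\ge1$,*
$$\Psi(\Lambda)\le3+2\ln(\Lambda R)+L\cdot C(\Lambda,\Lambda R).$$

*Proof.* Comparing $\sigma$ with a profile inside $T$ gives $\mathsf{SUM}(\sigma)\le\Phi(\sigma)\le H(W)$, as in (3). Define
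$$B=T\cup\{e:k_e>\Lambda\},\qquad \ell_e=\begin{cases}c_e&\text{if }e\in B,\\ \rho c_e&\text{otherwise.}\end{cases}$$
Then $\ell(B)\le1+H(W)$. Apply Lemma 4 to the paths of $\sigma$. Claim 1 gives $c(A\setminus B)\le a\,\ell(B)/\rho\le1$. Hence
$$X:=T\cup(A\setminus B)\quad\text{satisfies}\quad c(X)\le2.\tag{6}$$

Let $\sigma'$ be a profile in which player $i$ uses a path inside $(P_i\cap B)\cup D_i$. Denote its loads by $k'_e$, and let $\Delta_e=\sum_{i:e\in D_i}w_i$. Then $k'_e\le k_e+\Delta_e$.

Edges outside $B$ have load at most $\Lambda$ in $\sigma$. Claim 3 therefore gives
$$\sum_ec_e\Delta_e\le\sum_iw_i\,\ell(D_i)\le2t\rho\sum_{e\notin B}c_ek_e\le2t\rho\Lambda H(W)=\Lambda R.\tag{7}$$

For $M\ge1$ and $z\ge0$ we have $1+z\le M(1+z/M)$, and so
$$\ln(1+z)\le\ln M+z/M.$$
We combine this inequality with (2) on three classes of edges.

- **Edges with $k_e\le\Lambda$.** Such an edge lies in no $P_i\cap B$, because $T$ is unused in $\sigma$. Thus $k'_e\le\Delta_e$. If $e\notin X$, then $e\notin A\cup B$ and $k'_e=0$. If $e\in X$, then
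$$H(k'_e)\le1+\ln(1+\Delta_e)\le1+\ln(\Lambda R)+\frac{\Delta_e}{\Lambda R}.$$

- **Edges with $\Lambda<k_e\le\Lambda R$.** Here
$$H(k'_e)-H(k_e)\le\ln\Big(1+\frac{\Delta_e}{\Lambda}\Big)\le L+\frac{\Delta_e}{\Lambda R}.$$

- **Edges with $k_e>\Lambda R$.** Here
$$H(k'_e)-H(k_e)\le\frac{\Delta_e}{\Lambda R}.$$

Multiply by $c_e$ and sum over all edges. Using (6), (7) and the minimality of $\sigma$, we obtain
$$0\le\Phi(\sigma')-\Phi(\sigma)\le-\Psi(\Lambda)+2\big(1+\ln(\Lambda R)\big)+L\cdot C(\Lambda,\Lambda R)+1.\qquad∎$$

### 3.2 Main Theorem

**Theorem 1.** *In every undirected network design game, every potential minimizer $\sigma$ satisfies*
$$\mathsf{SUM}(\sigma)\le(10L+10\log_2\ln W)\cdot\mathsf{OPT}=O(\log\log W)\cdot\mathsf{OPT}.$$

*Proof.* Work in the setting of Lemma 2. For integers $u\ge1$, write $\Psi_u=\Psi(R^u)$. An edge with $k_e>R^u$ has $H(k_e)>uL$. Therefore
$$L\cdot C(R^u,R^{u+1})\le\frac{\Psi_{u+1}-\Psi_u}{u}.$$
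Lemma 5 with $\Lambda=R^u$ now gives
$$\Psi_u\le3+2(u+1)L+\frac{\Psi_{u+1}-\Psi_u}u.$$
Rearranging and using $L\ge3$, we get
$$\Psi_u\le(2u+1)L+\frac{\Psi_{u+1}}{u+1}.\tag{8}$$

We claim that
$$\Psi_u\le5uL\qquad\text{for all }u\ge2.\tag{9}$$
This holds for all sufficiently large $u$, because $\Psi_u\le H(W)$. If it holds for $u+1$ and $u\ge2$, then (8) gives $\Psi_u\le(2u+6)L\le5uL$. So (9) follows by downward induction.

Every used edge has $H(k_e)\ge1$. Hence $C(0,R^2)\le\Psi_2\le10L$. For $u=2^j$ with $j\ge1$, inequality (9) gives
$$C(R^u,R^{2u})\le\frac{\Psi_{2u}}{uL}\le10.$$
These ranges cover all loads above $R^2$. Loads are at most $W$, so the $j$-th range is empty unless $2^j<\ln W$. Adding the contributions proves the theorem. ∎

In unweighted games, potential minimizers are pure Nash equilibria and $W=n$. This gives our main result.

**Corollary 1.** *The price of stability of undirected network design games with fair cost sharing and $n$ unweighted players is $O(\log\log n)$.*

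### 3.3 Application to Weighted Players

**Cor. 2.** *Every undirected network design game with weights in $[1,w_{\max}]$ has a $4(1+\ln(1+w_{\max}))$-approximate equilibrium of cost $O(\log\log W)\cdot\mathsf{OPT}$.*

*Proof.* Consider a player of weight $w$ on an edge whose other users have total weight $y\ge0$. Put $z=w/(1+y)\le w_{\max}$. By (1),
$$\frac12\cdot\frac w{y+w}\le\frac w{1+y+w}\le H(y+w)-H(y)\le2\ln(1+z).$$
Since $\ln(1+z)\le z$, we also have
$$\ln(1+z)\le\big(1+\ln(1+z)\big)\frac z{1+z}\le\big(1+\ln(1+w_{\max})\big)\frac w{y+w}.$$

Thus, on any path, a player's marginal contribution to $\Phi$ lies between $1/2$ and $2(1+\ln(1+w_{\max}))$ times her payment. In a potential minimizer, each player's path minimizes this contribution. The approximation factor follows, and Theorem 1 bounds the cost. ∎

## 4 The Case of a Common Sink

In this section games are unweighted, and all players have the same sink.

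### 4.1 An Explicit Upper Bound

**Theorem 2.** *In an undirected multicast game, every potential minimizer $\sigma$ satisfies $\mathsf{SUM}(\sigma)\le(6\log_2\ln n+18)\cdot\mathsf{OPT}$.*

*Proof.* Let $T$ be an optimal tree, scaled so that $c(T)=1$. Fix an integer $\lambda\ge1$ and set $\Lambda=16\lambda^2$.

Take a closed walk from the sink that traverses each edge of $T$ twice. Order the players by the first visit to their sources. Split them into consecutive groups of exactly $\Lambda$ players, with fewer than $\Lambda$ left over at the end.

Each group chooses a uniformly random leader. Its members move along the walk to the leader's source and then follow the leader's path in $\sigma$. The leftover players follow the walk to its end. Different groups use non-overlapping portions of the walk, so these movements put load at most $2\Lambda$ on each edge of $T$.

Let $Y_e$ be the number of leaders whose path contains $e$. Then $\mathbb E[\Lambda Y_e]\le k_e$. By subadditivity of $H$ and minimality of $\sigma$,
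$$\Phi(\sigma)\le H(2\Lambda)+\sum_ec_e\,\mathbb E[H(\Lambda Y_e)].$$
Concavity gives $\mathbb E[H(\Lambda Y_e)]\le H(k_e)$ for every edge. If $1\le k_e\le\lambda$, subadditivity gives the stronger bound
$$\mathbb E[H(\Lambda Y_e)]\le\mathbb E[Y_e]\,H(\Lambda)\le\frac{H(16\lambda^2)}{16\lambda}\le\frac14\le\frac{H(k_e)}4.$$
Hence $\frac34\Psi(\lambda)\le H(32\lambda^2)$. Since loads are integers, it follows that $\Psi(x)\le6+3\ln x$ for every real $x\ge1$.

Edges of load at most $\exp(2)$ therefore cost at most 12. For $j\ge1$,
$$C\big(\exp(2^j),\exp(2^{j+1})\big)\le\frac{6+3\cdot2^{j+1}}{2^j}=6+\frac6{2^j}.$$
Summing over the $j$ with $2^j<\ln n$ completes the proof. ∎

### 4.2 A Lower Bound for Potential Minimizers

**Theorem 3.** *For infinitely many $n$, there is an undirected multicast game with $n$ players in which every potential minimizer costs $\Omega(\log\log n/\log\log\log n)\cdot\mathsf{OPT}$.*

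*Proof.* Fix $r\ge2$ and put $b_j=2r-j$. Define graphs $G_1,\dots,G_r$, each with two *poles*.

- $G_1$ is a single *direct edge* of cost $2b_1$.
- $G_j$ has a direct edge of cost $2^jb_j$ between its poles. In parallel with this edge, two copies of $G_{j-1}$ are joined in series at a *midpoint*.

Define
$$n_1=0,\qquad\lambda_1=1,\qquad n_j=2n_{j-1}+\lambda_{j-1},\qquad\lambda_j=(3n_j)^{2r}\quad(j\ge2).$$

The game is played on $G_r$. One pole is the sink, and the other is the source of $\lambda_r$ players. The midpoint of every copy of $G_j$ is the source of $\lambda_{j-1}$ players. Thus $n_j$ players start at inner vertices of a copy of $G_j$. At least $\lambda_j$ players start at each of its poles other than the sink.

Fix a potential minimizer. We claim that any player who crosses a copy of $G_j$ from pole to pole uses its direct edge. This is trivial for $j=1$.

For $j\ge2$, suppose that a player crosses from a pole $u$ through the midpoint. By induction, she uses the direct edges of both copies of $G_{j-1}$. By Lemma 1, so do all $F\ge\lambda_j$ players whose paths contain $u$. Any other user of these two edges starts at an inner vertex, so there are at most $n_j$ other users.

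Move the $F$ players to the direct edge of $G_j$. The potential changes by at most
$$2^jb_jH(F)-2^jb_{j-1}\big(H(F)-H(n_j)\big)=2^j\big(b_{j-1}H(n_j)-H(F)\big).$$
This is negative, because $H(F)>\ln\lambda_j=2r\ln(3n_j)>2rH(n_j)$. The contradiction proves the claim.

The players at the midpoint of a copy of $G_j$ must cross one of its two copies of $G_{j-1}$. By the claim, they use that copy's direct edge. There are $2^{r-j}$ copies of $G_j$, so the social cost is at least
$$\sum_{j=2}^r2^{r-j}\,2^{j-1}b_{j-1}\ge(r-1)\,r\,2^{r-1}.$$
The copies of $G_1$ form a spanning path, which gives $\mathsf{OPT}\le2^rb_1\le r\,2^{r+1}$. The ratio is therefore at least $(r-1)/4$.

Finally, $3n_{j+1}\le9\lambda_j\le(3n_j)^{2r+2}$ for $j\ge2$, and $n\le n_{r+1}$. Hence $\log\log n=O(r\log r)$, that is, $r=\Omega(\log\log n/\log\log\log n)$. ∎

## 5 Open Problems and Research Directions

The price of stability of undirected network design games now lies between 2.245 and $O(\log\log n)$. We have not determined whether it is constant, even for multicast games. Theorem 3 concerns potential minimizers only, so it gives no lower bound on the price of stability.

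Two further questions remain. The first is to close the triply logarithmic gap between Theorems 1 and 3. The second is whether an equilibrium of cost $O(\log\log n)\cdot\mathsf{OPT}$ can be found in polynomial time.

## Appendix A. Missing Proofs from Section 3

### A.1 Proof of Lemma 1

Suppose that players $i$ and $j$ use different subpaths $Q$ and $Q'$ between $u$ and $v$. Let $z=\mathbf 1_{Q'}-\mathbf 1_Q\ne0$, and let $k$ be the load vector.

Replacing $Q$ by $Q'$ for player $i$ gives a profile with loads at most $k+w_iz$. Replacing $Q'$ by $Q$ for player $j$ gives a profile with loads at most $k-w_jz$.

Both vectors are non-negative, and $k$ lies strictly between them. The function $x\mapsto\sum_ec_eH(x_e)$ is increasing and strictly concave. So one of the two profiles has smaller potential, a contradiction. ∎

### A.2 Proof of Lemma 2

Let $\sigma$ be a potential minimizer and $T$ an optimal forest. Scale the costs so that $c(T)=1$. Form a new multigraph from the edges used by $\sigma$ and a fresh copy of $T$, identifying the two parts only at terminals.

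Every profile of the new graph projects to walks in the original graph. Since $H$ is subadditive, projection does not increase the potential. Hence $\sigma$ remains a potential minimizer. Its social cost is unchanged, and it uses no edge of the copy of $T$.

Next, replace each maximal path whose inner vertices are non-terminals of degree two by one edge of the same total cost. Every strategy uses all of such a path or none of it, so this does not change the game.

It remains to count vertices.

- There are at most $2n$ terminals.
- The forest $T$ has at most $2n$ leaves, and hence at most $2n$ vertices of degree three or more.
- By Lemma 1, any two paths of $\sigma$ that meet intersect in a single subpath. A vertex of degree three or more in their union is an end of one such intersection. There are at most $n(n-1)$ of these ends.

The total is at most $n^2+3n\le3n^2$. ∎
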